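\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\bP}{\mathbf P}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\wh}{\widehat}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
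\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Multidimensional progressions with distinct degrees]{Polylogarithmic bounds in the multidimensional polynomial Szemer\'edi theorem for distinct degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a polylogarithmic bound in the multidimensional polynomial Szemer\'edi theorem over the integers for all progressions $x,x+p_1(t)u_1,\dots,x+p_m(t)u_m$ in which the $p_i$ are jointly intersective and have distinct degrees. More generally, let $P_1,\dots,P_m\in\Z[t]^k$ be nonzero, jointly intersective vector polynomials of degree at most $d$, and suppose that no degree occurs in the coordinate spaces of two different $P_i$. Then every $A\subset[N]^k$ without a nondegenerate configuration $x,x+P_1(t),\dots,x+P_m(t)$ satisfies $|A|\ll N^k(\log N)^{-c}$, where $c=c(d)>0$. We also find a popular difference with a bound of the same shape. Earlier bounds of this shape required either $k=1$ or monomial shifts.
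\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $P_1,\dots,P_m\in\Z[t]^k$ be vector polynomials. We ask how dense a set $A\subset[N]^k$ can be if it contains no progression
\begin{equation}\label{eq:progression}
 x,\ \ x+P_1(t),\ \ \dots,\ \ x+P_m(t)
\end{equation}
with $t\in\Z$ \emph{nondegenerate}, by which we mean that the $m+1$ points are distinct. For the analogous question over prime fields, He and Shao \cite{HS} recently obtained a power saving for a large class of vector polynomials. Here we work over the integers, the original setting of the problem, and prove a polylogarithmic bound in every dimension under a distinct-degree hypothesis.

\subsection{Main results}

Let $W_i\subset\Q[t]$ be the span of the $k$ coordinates of $P_i$, and let
\[
 B_i=\{\deg p:\ p\in W_i,\ p\ne0\}.
\]
We call $P=(P_1,\dots,P_m)$ \emph{degree separated} if $B_1,\dots,B_m$ are nonempty and pairwise disjoint. We call $P$ \emph{jointly intersective} if for every $q\ge1$ there is an integer $t$ with $P_i(t)\equiv0\pmod q$ for all $i$. The second condition holds when the constant terms vanish. It is necessary for any bound of the form $o(N^k)$, as the sets $q\Z^k$ show.

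\begin{theorem}\label{thm:main}
Let $P_1,\dots,P_m\in\Z[t]^k$ have degree at most $d$, and suppose that $P$ is degree separated and jointly intersective. For every $0<\eta<1$ there are constants $C=C(d,\eta)$ and $C_0=C_0(P,\eta)$ with the following property. If $A\subset[N]^k$ has density $\delta>0$ and $N\ge\exp(C_0\delta^{-C})$, then
\[
 \#\{x:\ x,\,x+P_1(t),\dots,x+P_m(t)\in A\}\ge(1-\eta)\delta^{m+1}N^k
\]
for some nondegenerate $t$ with $1\le t\le\exp(C_0\delta^{-C})$.
\end{theorem}

Taking $\eta=1/2$ gives the density bound.

\begin{corollary}\label{cor:density}
Let $P$ be as in Theorem \ref{thm:main}, and let $N\ge2$. If $A\subset[N]^k$ contains no nondegenerate progression \eqref{eq:progression}, then
\[
 |A|\ll_P N^k(\log N)^{-c}
\]
for some $c=c(d)>0$. In particular, this holds for
\[
 x,\ \ x+p_1(t)u_1,\ \ \dots,\ \ x+p_m(t)u_m
\]
whenever $u_1,\dots,u_m\in\Z^k$ are nonzero and $p_1,\dots,p_m\in\Z[t]$ are nonzero, jointly intersective polynomials of distinct degrees.
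\end{corollary}

For example, the corollary applies in $\Z^2$ to each of the pairs
\[
 (t,0),\ (0,t^2+t);\qquad\quad (t,t^3),\ (t^2,t^4+t);\qquad\quad (p(t),0),\ (0,tp(t)),
\]
where $p(t)=(t^3-19)(t^2+t+1)$ is intersective and has no rational root.

The analytic input is an integer counterpart of the counting formula in \cite{HS}. Row reduction over $\Z$ shows that the group generated by the coordinates of $P_i$ has a basis $(\gamma_j)_{j\in B_i}$ with $\deg\gamma_j=j$. So if $P$ is degree separated, we can write
\begin{equation}\label{eq:normal-form}
 P_i(t)=\sum_{j\in B_i}\gamma_j(t)v_j,\qquad v_j\in\Z^k.
\end{equation}
Every common root of the $P_i$ modulo $q$ is a root of each $\gamma_j$ modulo $q$. In particular, $0\notin B_i$ when $P$ is jointly intersective. Fix a positive integer $Q_*$ that is divisible by the leading coefficients of the $\gamma_j$ and exceeds the sum of the absolute values of all their coefficients. For a finite set $T\subset\Z$ and functions on $G=(\Z/N\Z)^k$, put
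\[
 \Lambda_T(f_0,\dots,f_m)=\E_{x\in G}\E_{t\in T}f_0(x)\prod_{i=1}^mf_i(x+P_i(t)),
\]
and write $\tau_hf(x)=f(x+h)$.

\begin{theorem}\label{thm:counting}
There are a positive integer $a=a(d)$ and a constant $c=c(d)>0$ with the following property. Let $P$ be degree separated with $B_1,\dots,B_m\subset[d]$. Let $w\ge2$ and $M\ge1$ be integers, let $Q$ be a positive multiple of $Q_*w!$, and let $T\subset[M]$ be an arithmetic progression with step dividing $Q$ and at least $M/Q$ terms. Suppose that
\[
 h_i=\sum_{j\in B_i}y_jv_j,\qquad y_j\in Q^a\Z,\qquad |y_j|\le M^j/Q^a.
\]
Then for all $1$-bounded $f_0,\dots,f_m:G\to\C$,
\[
 \Lambda_T(f_0,\dots,f_m)=\Lambda_T(f_0,\tau_{h_1}f_1,\dots,\tau_{h_m}f_m)+O_d(w^{-c}).
\]
\end{theorem}

After averaging over the $y_j$, this says that each $f_i$ can be replaced by a local average along the span of the coefficients of $P_i$.

Our last result explains why a power of the logarithm is a natural limit for this class of progressions. Let $\rho_m(L)$ be the largest density of a subset of $(\Z/L\Z)^m$ containing no corner $x,x+ue_1,\dots,x+ue_m$ with $u\ne0$.

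\begin{proposition}\label{prop:barrier}
Let $k=m$ and $P_i(t)=(t+2t^{i+1})e_i$. For $N=2^{2^R}$ there is a subset of $[N]^m$ of density at least $\prod_{r=0}^R\rho_m(2^{2^r})$ containing no progression \eqref{eq:progression} with $t\ne0$.
\end{proposition}

For $m\ge2$, Behrend's construction \cite{Behrend} makes this density at least $\exp(-O_m(\sqrt{\log N}))$. Thus the power saving of \cite{HS} is false over the integers. Moreover, a proof of Corollary \ref{cor:density} with arbitrarily large $c$ would show that $\inf_r\rho_m(2^{2^r})=0$ for every $m$, and would therefore contain a proof of the multidimensional Szemer\'edi theorem.

\subsection{Relation to prior works}

Bergelson and Leibman \cite{BL} proved the bound $|A|=o(N^k)$ for all polynomials with zero constant terms, and Bergelson, Leibman and Lesigne \cite{BLL} extended it to jointly intersective polynomials when $k=1$. Frantzikinakis and Sclosa \cite{FS} treated pairwise independent jointly intersective polynomials in higher dimensions. Popular differences for progressions in fixed directions were found by Chu, Frantzikinakis and Host \cite{CFH} for monomials of distinct degrees, and by Frantzikinakis and Kuca \cite{FK} for linearly independent polynomials with zero constant terms. All of these results are qualitative.

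Over $\F_p$, Peluse \cite{Peluse} obtained a power saving for linearly independent polynomials. Kuca \cite{Kuca} extended this to fixed directions in $\F_p^k$, and He and Shao \cite{HS} to vector polynomials for which the sum $W_1+\dots+W_m$ is direct. Degree separation implies that this sum is direct, but it is a stronger condition. We therefore do not obtain a full integer analogue of \cite{HS}: our argument says nothing about a pair such as $(t^2,0),(0,t^2+t)$.

Over $\Z$ with $k=1$, Peluse and Prendiville \cite{PP,PPlog} treated $x,x+t,x+t^2$. For distinct degrees and zero constant terms, Peluse \cite{PeluseBounds} proved the density bound $(\log\log N)^{-c}$, and Shao and Wang \cite{SW} improved it to $(\log N)^{-c}$. Krause, Mousavi, Tao and Ter\"av\"ainen \cite{KMTT} obtained the same shape of bound with shifted prime parameters. Corollary \ref{cor:density} extends the bound of Shao and Wang to every dimension and to all jointly intersective families.

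For $k\ge2$, Peluse, Prendiville and Shao \cite{PPS} proved a polylogarithmic bound for the corner $(x,y),(x+t,y),(x,y+t^2)$. The closest result to ours is that of Guo, Miao and Zhan \cite{GMZ}, who extended this to the monomial shifts $t^{d_i}e_i$ with distinct $d_i$. Both papers also produce popular differences, with an additive error term, and both use the homogeneity of monomials under dilation. An appendix to \cite{GMZ} discusses a possible approach to more general polynomials. Kravitz, Kuca and Leng \cite{KKLcorners} proved a triple logarithmic bound for corners whose side is a single polynomial with a simple integer root.

For shifts in fixed directions, Theorem \ref{thm:counting} is closely related to the inverse theorem of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. We need vector polynomials, and we need an error term that does not deteriorate as $Q$ grows, so we give a separate proof. Apart from standard inequalities, its only external input is the box norm estimate of Kravitz, Kuca and Leng \cite{KKL}.

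\subsection{Proof sketch of Theorem \ref{thm:main}}

Theorem \ref{thm:counting} replaces $1_A$ by its local averages at a fine scale, in a different subspace for each $i$. The resulting count is easy to bound from below if these averages hardly change under the shifts $P_i(t)$, which live at a coarser scale. The task is to find a scale at which this happens.

In one dimension this can be done by a density increment. In higher dimensions an increment is found only on individual cosets of a proper subspace, and these need not contain a copy of the progression. For this reason \cite{PPS,GMZ} use an energy increment, which takes $\delta^{-O(1)}$ steps. For monomials each step multiplies the modulus by $\delta^{-O(1)}$. For general polynomials each step raises the modulus to a power, and the same scheme gives only a doubly logarithmic bound.

We use entropy in place of energy. The entropy of $1_A/\delta$ is $\log(1/\delta)$, so among $O(\log(2/\delta))$ consecutive scales there is one at which the normalized local averages are shift invariant up to a small \emph{constant} error in $L^1$. Such an error is too large to be discarded term by term, because the other factors can be as large as $1/\delta$. However, all the functions are nonnegative, and Lemma \ref{lem:lower} shows that constant accuracy is enough for a lower bound. Pigeonholing over scales goes back to Bourgain \cite{Bourgain}, and entropy is used for related purposes by Fox \cite{Fox} and Tao \cite{Tao}.

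The proof of Theorem \ref{thm:counting} has the same three stages as the proof in \cite{HS}: box norm control, norm smoothing in the sense of \cite{FK,Kuca}, and degree lowering in the sense of \cite{Peluse,PP}. The new ingredient is Lemma \ref{lem:convexity}, a form of the dual-difference interchange that follows from convexity alone. It performs both of the last two stages on a single dual function. We never move the control from one function to another, and we need no rank analysis of frequencies.

\subsection*{Notation}

We write $[N]=\{1,\dots,N\}$, $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and $\|x\|_{\T}$ is the distance from $x$ to $\Z$. Norms $\|\cdot\|_q$ on a finite abelian group are taken with respect to the uniform probability measure. For a probability measure $\nu$ we put $\nu*f=\E_{h\sim\nu}\tau_hf$. All the measures with which we convolve are symmetric. Unless indicated otherwise, implied constants depend only on $d$, and so does the exponent $c>0$, which may decrease from line to line.

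\section{Proof outline}\label{sec:outline}

We now state the steps in the proof of Theorem \ref{thm:counting}. Until the end of Section \ref{sec:lowering}, $G$ is any finite abelian group and $v_1,\dots,v_d$ are any elements of $G$. For $B\subset[d]$ and $y\in\Z^d$, write $v_B(y)=\sum_{j\in B}y_jv_j$.

\subsection{Counting operators and induction setup}

\begin{definition}\label{def:frame}
A \emph{frame} $(w,Q,M,\gamma,T)$ consists of positive integers $w,Q,M$, a tuple $\gamma=(\gamma_1,\dots,\gamma_d)$ of integer polynomials, and a set $T\subset[M]$, such that:
\begin{enumerate}
\item $w\ge2$ and $w!$ divides $Q$;
\item $\gamma_j$ has degree $j$, its leading coefficient $\lc(\gamma_j)$ divides $Q$, and all its coefficients other than the constant term have absolute value at most $Q$;
\item $T=\{t_0+qz:z\in[K]\}$, where $q\ge1$ divides $Q$ and $K\ge M/Q$.
\end{enumerate}
\end{definition}

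Replacing $\gamma$ by $\gamma+y$ for any $y\in\Z^d$ gives another frame. For $B\subset[d]$ and an integer $a\ge1$, define the box
\[
 \Gamma_B(Q^a)=\{y\in Q^a\Z^d:\ |y_j|\le M^j/Q^a\text{ for }j\in B,\ \ y_j=0\text{ for }j\notin B\},
\]
and put $\Gamma(Q^a)=\Gamma_{[d]}(Q^a)$. These boxes decrease with $a$. The $j$th side of $\Gamma_B(Q^a)$, for $j\in B$, has at least $M^j/Q^{2a}$ points, and an element of $\Gamma_B(Q^{a+1})$ moves it by at most $M^j/Q^{2a+1}$ places. Hence
\begin{equation}\label{eq:folner}
 |\Gamma_B(Q^a)\,\triangle\,(\Gamma_B(Q^a)+y)|\ll Q^{-1}|\Gamma_B(Q^a)|
 \qquad\text{for }y\in\Gamma_B(Q^{a+1}).
\end{equation}

Let $B_1,\dots,B_m\subset[d]$ be disjoint sets, which we call blocks. A \emph{twist} is any function $\theta:G\to\R^d$ with $\theta_j=0$ for all $j\in B_1\cup\dots\cup B_m$. Twists play the role of the eigenfunctions in \cite{Kuca,HS}. Given a frame, a twist, functions $f_1,\dots,f_m$ on $G$ and $y\in\Z^d$, define
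\begin{equation}\label{eq:average}
 \cA^y(x)=\E_{t\in T}\,e\big(\theta(x)\cdot(\gamma(t)+y)\big)\prod_{i=1}^mf_i\big(x+v_{B_i}(\gamma(t)+y)\big).
\end{equation}

\begin{theorem}\label{thm:twisted}
There are a positive integer $a=a(d)$ and a constant $c=c(d)>0$ such that, for every frame, all blocks, every twist and all $1$-bounded $f_1,\dots,f_m$,
\[
 \|\cA^y-\cA^0\|_1\ll w^{-c}\qquad\text{for all }y\in\Gamma(Q^a).
\]
\end{theorem}

Theorem \ref{thm:counting} follows by taking $\theta=0$, and taking $\gamma_j=t^j$, $v_j=0$ and $y_j=0$ for those $j$ that lie in no block.

We prove Theorem \ref{thm:twisted} by induction on the \emph{complexity} $|B_1|+\dots+|B_m|\le d$. If $M<Q^2$ and $a\ge d$, then $\Gamma(Q^a)=\{0\}$ and there is nothing to prove. So we may assume that
\begin{equation}\label{eq:M-large}
 M\ge Q^2.
\end{equation}
An empty block contributes a $1$-bounded factor independent of $t$ and $y$, and can be deleted. Thus we may also assume that all blocks are nonempty, and in particular that $m\le d$.

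Complexity zero is treated in Lemma \ref{lem:base}. For positive complexity, let $n$ be the largest element of $B_1\cup\dots\cup B_m$, and relabel so that $n\in B_m$. We write
\[
 B=B_m,\qquad P_i(t)=v_{B_i}(\gamma(t)),
\]
and we write $\cA^y(u)$ for \eqref{eq:average} with $f_m=u$. Let $\lambda_a$ and $\nu_a$ be the distributions of $v_B(y)$ when $y$ is uniform in $\Gamma_{\{n\}}(Q^a)$ and in $\Gamma_B(Q^a)$, respectively. So $\lambda_a$ averages in the direction $v_n$ alone, while $\nu_a$ averages in all the directions of the last block.

\subsection{Initial control by higher-order norms}

Fix the frame and the blocks. Call a family $(g_t)_{t\in T}$ of functions on $G$ \emph{admissible} if
\[
 g_t(x+P_m(t))=f_0(x)\,e(\theta(x)\cdot\gamma(t))\prod_{i=1}^{m-1}f_i(x+P_i(t))
\]
for some twist $\theta$ and some $1$-bounded $f_0,\dots,f_{m-1}$. Admissible families are closed under translation, change of sign, complex conjugation and termwise multiplication. Let $\cS$ be the convex hull of the \emph{dual functions} $\E_{t\in T}g_t$, taken over all admissible families. It is a convex, symmetric, translation invariant set of $1$-bounded functions. Define
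\begin{equation}\label{eq:S-norm}
 \|u\|_{\cS}=\sup_{D\in\cS}|\E_xu(x)D(x)|=\sup_{\theta,f_1,\dots,f_{m-1}}\|\cA^0(u)\|_1.
\end{equation}
The two suprema agree because $\E_xu(x)\E_tg_t(x)=\E_xf_0(x)\cA^0(u)(x)$.

\begin{proposition}[Box norm control]\label{prop:pet}
There is a positive integer $s\ll1$ such that every $1$-bounded $u:G\to\C$ satisfies
\[
 \|u\|_{\cS}\ll\|u\|_{\lambda_{d+1}^{\times s}}^c+w^{-c}.
\]
\end{proposition}

Box norms are defined in Section \ref{sec:prelim}, and the proposition is proved in Section \ref{sec:pet}.

\subsection{Norm smoothing and degree lowering}

The induction hypothesis is used only when $f_m$ has one of two special forms.

\begin{definition}\label{def:structured}
A $1$-bounded function $u:G\to\C$ is \emph{structured at level $a$} if one of the following holds.
\begin{enumerate}
\item For all $x\in G$ and $l\in\Gamma_{\{n\}}(Q^a)$, we have $u(x+v_B(l))=u(x)+O(1/Q)$.
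\item For each $x\in G$ there is $\varrho_x\in L^1(\T^B)$ with $\|\varrho_x\|_{L^1}\ll1$ such that
\[
 u(x+v_B(l))=\int_{\T^B}\varrho_x(\xi)e(\xi\cdot l)\,d\xi+O(1/Q)
 \qquad\text{for all }l\in\Gamma_B(Q^a).
\]
\end{enumerate}
\end{definition}

\begin{proposition}[Counting with a structured factor]\label{prop:structured}
Assume Theorem \ref{thm:twisted} for all smaller complexities. For every $a\ge1$ there is an integer $a'>a$, depending only on $a$ and $d$, such that whenever $u$ is structured at level $a$,
\begin{equation}\label{eq:structured1}
 \|\cA^y(u)-\cA^0(u)\|_1\ll w^{-c}\qquad\text{for all }y\in\Gamma(Q^{a'}),
\end{equation}
uniformly in the twist and in the $1$-bounded functions $f_1,\dots,f_{m-1}$. Moreover,
\begin{equation}\label{eq:structured2}
 \|u\|_{\cS}\le\|\nu_{a'}*u\|_1+O(w^{-c}).
\end{equation}
\end{proposition}

This is proved in Section \ref{sec:structured}. In Section \ref{sec:lowering} we use the first kind of structure to turn each copy of $\lambda$ in Proposition \ref{prop:pet} into a copy of $\nu$, and the second kind to merge two copies of $\nu$ into one. The outcome is the following.

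\begin{proposition}[Control of dual functions by local averages]\label{prop:dual}
Assume Theorem \ref{thm:twisted} for all smaller complexities. There is a positive integer $a\ll1$ such that every $D\in\cS$ satisfies
\[
 \|D\|_2\ll\|\nu_a*D\|_2^c+w^{-c}.
\]
\end{proposition}

Since $\cS$ is convex, this can be applied to $\frac12(D-\nu_{a+1}*D)$. It follows that $f_m$ can be replaced by $\nu_{a+1}*f_m$, which is structured, and this closes the induction. The entropy argument leading to Theorem \ref{thm:main} is in Section \ref{sec:entropy}. It uses only the statement of Theorem \ref{thm:counting}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Box norms}

Put $\Delta_hf=f\,\overline{\tau_hf}$ for $h\in G$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ for $h\in G^s$. Let $\cB=(\mu_1,\dots,\mu_s)$ be a list of symmetric probability measures on $G$. We write $h\sim\cB$ when $h_1,\dots,h_s$ are independent and each $h_j$ is the difference of two independent samples from $\mu_j$. For $s\ge1$ the box norm is defined by
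\[
 \|f\|_{\cB}^{2^s}=\E_{x\in G}\E_{h\sim\cB}\Delta_hf(x).
\]
By the Gowers--Cauchy--Schwarz inequality it is a seminorm. It does not depend on the order of the list, and it is unchanged when $f$ is translated or conjugated. We write $\mu^{\times s}$ for $s$ copies of $\mu$. If $\cB$ has length $b\ge0$, then
\begin{equation}\label{eq:recursion}
 \|f\|_{\cB,\mu}^{2^{b+1}}=\E_{h\sim\cB}\|\mu*\Delta_hf\|_2^2,
\end{equation}
where $\Delta_hf=f$ if $\cB$ is empty.

\begin{lemma}\label{lem:monotone}
Suppose that translation by any element of the support of $\mu'$ changes $\mu$ by at most $\varepsilon$ in $\ell^1$. Then for every $1$-bounded $f$ and every list $\cB$ of length $b\ge0$,
\[
 \|f\|_{\cB,\mu}^{2^{b+1}}\le\|f\|_{\cB,\mu'}^{2^{b+1}}+2\varepsilon.
\]
\end{lemma}

\begin{proof}
For $1$-bounded $F$ we have $\|\mu*F\|_2\le\|\mu*(\mu'*F)\|_2+\varepsilon\le\|\mu'*F\|_2+\varepsilon$. These norms are at most $1$, so $\|\mu*F\|_2^2\le\|\mu'*F\|_2^2+2\varepsilon$. Now apply \eqref{eq:recursion}.
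\end{proof}

Let $\cC$ denote complex conjugation. For $h'\in G^r$ and a list $\cL$ of length $r\ge1$, put
\[
 \Delta^*_{h'}F(x)=\prod_{\omega\in\{0,1\}^r\setminus\{0\}}\cC^{|\omega|}F(x+\omega\cdot h'),
 \qquad
 \cD_{\cL}F=\E_{h'\sim\cL}\Delta^*_{h'}F.
\]
Then $\Delta_{h'}F=F\,\Delta^*_{h'}F$, and $\Delta^*_{h'}$ commutes with every $\Delta_h$.

\subsection{Short progressions}

\begin{lemma}\label{lem:localize}
Let $(w,Q,M,\gamma,T)$ be a frame, let $a\ge1$, and put $b=2a+2d+3$. Apart from at most $|T|/Q$ elements, $T$ can be partitioned into sets $T'$ such that $(w,Q^b,M,\gamma,T')$ is a frame and
\begin{equation}\label{eq:localize}
 \gamma(t)+y-\gamma(t')\in\Gamma(Q^a)\qquad\text{for all }t,t'\in T'\text{ and }y\in\Gamma(Q^{a+1}).
\end{equation}
\end{lemma}

\begin{proof}
The step of $T$ divides $Q$, so $T$ is a disjoint union of at most $Q^{a+1}$ progressions of step $Q^{a+1}$. Cut each of these into consecutive pieces of exactly $\lceil M/Q^b\rceil$ terms. This leaves at most $Q^{a+1-b}M\le|T|/Q$ elements unused, and each piece $T'$ gives a frame with $Q^b$ in place of $Q$.

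If $t,t'\in T'$, then $Q^{a+1}$ divides $t-t'$, and $|t-t'|\le Q^{a+1-b}M$. Since $|\gamma_j'|\le d^2QM^{j-1}$ on $[0,M]$, the integer $\gamma_j(t)-\gamma_j(t')$ is a multiple of $Q^{a+1}$ of absolute value at most $d^2Q^{a+2-b}M^j\le M^j/Q^{a+1}$. Finally, the sum of two elements of $\Gamma(Q^{a+1})$ lies in $\Gamma(Q^a)$.
\end{proof}

\subsection{The boundary case of Theorem \ref{thm:twisted}}

We use Weyl's inequality in the following standard form; see for instance \cite[Proposition~4.3]{GT}. There is $C=C(d)$ such that if $0<\varepsilon<1/2$ and
\[
 \Big|\E_{z\in[K]}e\Big(\sum_{j=0}^d\beta_jz^j\Big)\Big|\ge\varepsilon,
\]
then some integer $1\le r\le\varepsilon^{-C}$ satisfies $\|r\beta_j\|_{\T}\le\varepsilon^{-C}K^{-j}$ for all $j\in[d]$.

\begin{lemma}\label{lem:base}
Theorem \ref{thm:twisted} holds in complexity zero.
\end{lemma}

\begin{proof}
Put $\varepsilon=w^{-1/C}$. We may assume that $\varepsilon<1/2$, since otherwise $w\ll1$. Fix $x$ and write $\theta=\theta(x)$. Then
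\[
 |\cA^y(x)-\cA^0(x)|\le|e(\theta\cdot y)-1|\,\big|\E_{t\in T}e(\theta\cdot\gamma(t))\big|.
\]
It suffices to show that the first factor is $O(1/Q)$ whenever the second is at least $\varepsilon$.

Write $\gamma_l(t_0+qz)=\sum_jb_{l,j}z^j$. By \eqref{eq:M-large} we have $|t_0|\le M$. So for $1\le j\le l$ the integer $b_{l,j}$ has absolute value at most $Q^{O(1)}M^{l-j}$, and $b_{j,j}=q^j\lc(\gamma_j)$ divides $Q^{d+1}$. The coefficient of $z^j$ in the phase is $\beta_j=\sum_{l\ge j}b_{l,j}\theta_l$. The integer $r$ given by Weyl's inequality is at most $w$, so it divides $Q$. As $K\ge M/Q$, we get
\[
 \|Q\beta_j\|_{\T}\le Q^{O(1)}M^{-j}\qquad(j\in[d]).
\]

We claim that $\|Q^{a_1}\theta_j\|_{\T}\le Q^{O(1)}M^{-j}$ for all $j$, for some positive integer $a_1\ll1$. Suppose that this is known for all indices larger than $j$. The formula for $\beta_j$ then gives $\|Q^{a_1}b_{j,j}\theta_j\|_{\T}\le Q^{O(1)}M^{-j}$. Multiplying by the integer $Q^{d+1}/b_{j,j}$ extends the claim to $j$, with $a_1+d+1$ in place of $a_1$. The claim follows by downward induction.

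For $a\ge a_1$ and $y\in\Gamma(Q^a)$ we now have $\|y_j\theta_j\|_{\T}\le|y_j|Q^{O(1)}M^{-j}\le Q^{O(1)-a}$. This is at most $1/Q$ once $a$ is large in terms of $d$.
\end{proof}

\section{PET induction and concatenation}\label{sec:pet}

In this section we deduce Proposition \ref{prop:pet} from the work of Kravitz, Kuca and Leng.

\subsection{The untwisted box norm estimate}

The following is a special case of \cite[Theorem~1.6]{KKL}.

\begin{theorem}\label{thm:KKL}
Let $\bP_0=0$ and $\bP_1,\dots,\bP_\ell\in\Z[z]^{k'}$ have degree at most $n$, coefficients bounded by $V$ in each coordinate, and nonconstant pairwise differences. Suppose that for each $j<\ell$ the difference $\bP_\ell-\bP_j$ has degree $n$ and leading coefficient $\bb_j$. There are a positive integer $r\ll_{n,\ell}1$ and a constant $1\le C\ll_{n,\ell,k'}1$ such that the following holds. Suppose that $C\varepsilon^{-C}\le K\le(N/V)^{1/n}$, and that $F_0,\dots,F_\ell$ are $1$-bounded functions supported on $[N]^{k'}$ with
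\[
 \Big|\sum_{\bn\in\Z^{k'}}\E_{z\in[K]}\prod_{j=0}^{\ell}F_j(\bn+\bP_j(z))\Big|\ge\varepsilon N^{k'}.
\]
Then
\[
 \sum_{\bn\in\Z^{k'}}\E_h\Delta_hF_\ell(\bn)\ge C^{-1}\varepsilon^CN^{k'}.
\]
Here $h$ has $r\ell$ independent entries. For each $j<\ell$, exactly $r$ of them have the form $(h'-h'')\bb_j$, with $h',h''$ independent and uniform in $[-K^n,K^n]\cap\Z$.
\end{theorem}

\subsection{Removal of the twist and completion of the proof}

Fix a twist $\theta$ and $1$-bounded functions $f_0,\dots,f_{m-1}$, and put $f_m=u$. We must bound $|\E_xf_0(x)\cA^0(u)(x)|$.

Substitute $t=t_0+qz$. Translating the $f_i$ removes the constant terms of the shifts and does not affect box norms. As $n$ is the largest element of any block and lies in $B_m$, the $i$th shift then takes the form
\[
 \sum_{j=1}^{n-1}z^jp_{i,j}+1_{i=m}\,z^nv,
 \qquad\text{where }p_{i,j}\in G\text{ and }v=q^n\lc(\gamma_n)v_n.
\]
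For each $x$, the phase $\theta(x)\cdot\gamma(t_0+qz)$ is a real polynomial in $z$ of degree at most $d$. The familiar identity $\sum_{l=0}^j(-1)^{j-l}\binom jl(b+lz)^j=j!\,z^j$ therefore provides functions $\phi_0,\dots,\phi_d:G\times\Z\to\R$ with
\begin{equation}\label{eq:phase}
 \theta(x)\cdot\gamma(t_0+qz)=\sum_{l=0}^d\phi_l(x,b+lz)\qquad\text{for all }x\in G\text{ and }b,z\in\Z.
\end{equation}

Let $\Z^{k'}$ have a basis consisting of $\be_*$, $\be_\circ$ and the vectors $\be_{i,j}$ for $i\in[m]$ and $1\le j<n$. Define a homomorphism $\pi:\Z^{k'}\to G$ by $\pi(\be_*)=v$, $\pi(\be_\circ)=0$ and $\pi(\be_{i,j})=p_{i,j}$. Take $\ell=d+m$ and
\[
 \bP_l(z)=lz\,\be_\circ\quad(0\le l\le d),\qquad
 \bP_{d+i}(z)=\sum_{j=1}^{n-1}z^j\be_{i,j}+1_{i=m}\,z^n\be_*\quad(i\in[m]).
\]
These polynomials satisfy the hypotheses of Theorem \ref{thm:KKL} with $V=d$. Indeed, if $n\ge2$ then every $\bb_j$ equals $\be_*$. If $n=1$ then $m=1$, because the blocks are nonempty, and $\bb_j=\be_*-j\be_\circ$. In both cases $\pi(\bb_j)=v$ for all $j$.

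Fix $x\in G$, and for $\bn\in[N]^{k'}$ with $\be_\circ$-coordinate $n_\circ$ put
\begin{align*}
 F_0(\bn)&=f_0(x+\pi\bn)\,e(\phi_0(x+\pi\bn,n_\circ)),\\
 F_l(\bn)&=e(\phi_l(x+\pi\bn,n_\circ))\qquad(l\in[d]),\\
 F_{d+i}(\bn)&=f_i(x+\pi\bn)\qquad(i\in[m]).
\end{align*}
Extend these functions by zero, and let $N\to\infty$ with everything else fixed. By \eqref{eq:phase}, for all but $o(N^{k'})$ points $\bn\in[N]^{k'}$ the average over $z$ in Theorem \ref{thm:KKL} equals the value of $f_0\cA^0(u)$ at $x+\pi\bn$. Also $\pi\bn$ equidistributes in the subgroup $H=\pi(\Z^{k'})$. After division by $N^{k'}$, the two left-hand sides in Theorem \ref{thm:KKL} therefore tend to
\[
 \varepsilon(x)=\big|\E_{x'\in x+H}f_0(x')\cA^0(u)(x')\big|
 \quad\text{and}\quad
 \beta(x)=\E_{x'\in x+H}\E_{h\sim\sigma^{\times s}}\Delta_hu(x')\ge0.
\]
Here $s=r\ell$, and $\sigma$ is the distribution of $hv$ for $h$ uniform in $[-K^n,K^n]\cap\Z$.

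If $\varepsilon(x)>0$, apply the theorem with $\varepsilon=\varepsilon(x)/2$. Either its lower bound on $K$ fails or its conclusion holds, so in all cases $\varepsilon(x)^C\ll\beta(x)+1/K$. By \eqref{eq:M-large} we have $K\ge Q$. Averaging over $x$ with Jensen's inequality gives
\[
 |\E_xf_0(x)\cA^0(u)(x)|^C\ll\|u\|_{\sigma^{\times s}}^{2^s}+1/Q.
\]

Finally, $q^n\lc(\gamma_n)$ divides $Q^{d+1}$. So every element of the support of $\lambda_{d+1}$ has the form $hv$ with $|h|\le M^n/Q^{d+1}\le K^n/Q$, and translation by it changes $\sigma$ by $O(1/Q)$ in $\ell^1$. Applying Lemma \ref{lem:monotone} $s$ times replaces $\sigma^{\times s}$ by $\lambda_{d+1}^{\times s}$. Since $Q\ge w$, Proposition \ref{prop:pet} follows. \qed

\section{Counting with a structured factor}\label{sec:structured}

In this section we prove Proposition \ref{prop:structured}. Let $a_0$ be an exponent for which Theorem \ref{thm:twisted} holds in all smaller complexities. Let $b$ be as in Lemma \ref{lem:localize}, and put $a'=a_0b>a$. Fix $y\in\Gamma(Q^{a'})$.

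Partition $T$ as in Lemma \ref{lem:localize}. The unused elements contribute $O(1/Q)$ to \eqref{eq:structured1}, so it is enough to prove \eqref{eq:structured1} with $T$ replaced by a single piece $T'$. The induction hypothesis applies to the frame $(w,Q^b,M,\gamma,T')$ and the shift $y$, because $y\in\Gamma((Q^b)^{a_0})$. Fix $t'\in T'$, and let $y'$ stand for either $0$ or $y$.

\subsection{The invariant case}

Suppose that $u$ satisfies Definition \ref{def:structured}(1), and put $u'=\tau_{\gamma_n(t')v_n}u$. By \eqref{eq:localize}, for all $x\in G$ and $t\in T'$,
\[
 u\big(x+v_B(\gamma(t)+y')\big)=u'\big(x+v_{B\setminus\{n\}}(\gamma(t)+y')\big)+O(1/Q).
\]
Up to an error $O(1/Q)$, the averages over $T'$ are therefore of the form \eqref{eq:average} with $f_m=u'$ and with $B$ replaced by $B\setminus\{n\}$. The function $\theta$ is still a twist, and the complexity has dropped by one. The induction hypothesis gives \eqref{eq:structured1}.

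\subsection{The case of an absolutely convergent Fourier expansion}

Suppose that $u$ satisfies Definition \ref{def:structured}(2). Apply that property at the point $x+v_B(\gamma(t'))$. By \eqref{eq:localize}, there are functions $\varrho'_x$ with $\|\varrho'_x\|_{L^1}\ll1$, independent of $t$ and $y'$, such that
\[
 u\big(x+v_B(\gamma(t)+y')\big)=\int_{\T^B}\varrho'_x(\xi)\,e\big(\xi\cdot(\gamma(t)+y')\big)\,d\xi+O(1/Q)
\]
for all $x\in G$ and $t\in T'$. Regard $\xi$ as a vector in $\R^d$ supported on $B$, and put
\[
 \cA_\xi^{y'}(x)=\E_{t\in T'}\,e\big((\theta(x)+\xi)\cdot(\gamma(t)+y')\big)\prod_{i=1}^{m-1}f_i\big(x+v_{B_i}(\gamma(t)+y')\big).
\]
With all averages taken over $T'$, we obtain
\[
 |\cA^y(u)(x)-\cA^0(u)(x)|\ll\max_{\xi\in\T^B}|\cA_\xi^y(x)-\cA_\xi^0(x)|+1/Q.
\]
For each $x$ choose $\xi(x)$ attaining the maximum. Since $B$ is disjoint from the other blocks, $x\mapsto\theta(x)+\xi(x)$ is a twist for the blocks $B_1,\dots,B_{m-1}$. These have smaller complexity, so the induction hypothesis again gives \eqref{eq:structured1}.

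\subsection{Proof of \eqref{eq:structured2}}

If $y$ is supported on $B$, then $\theta(x)\cdot y=0$ and $v_{B_i}(y)=0$ for $i<m$. Hence $\cA^y(u)=\cA^0(\tau_{v_B(y)}u)$. Averaging \eqref{eq:structured1} over $y\in\Gamma_B(Q^{a'})$ gives
\[
 \|\cA^0(u)\|_1\le\|\cA^0(\nu_{a'}*u)\|_1+O(w^{-c})\le\|\nu_{a'}*u\|_1+O(w^{-c}).
\]
By \eqref{eq:S-norm}, this proves \eqref{eq:structured2}. \qed

\section{Norm smoothing and degree lowering}\label{sec:lowering}

In this section we prove Proposition \ref{prop:dual} and finish the proof of Theorem \ref{thm:twisted}. We assume that theorem for all smaller complexities.

\subsection{Dual-difference interchange by convexity}

The next lemma takes the place of the Cauchy--Schwarz argument introduced in \cite{Peluse,PP}.

\begin{lemma}\label{lem:convexity}
Let $D\in\cS$, and let $\cB$ and $\cL$ be lists of lengths $b\ge0$ and $r\ge1$. Then
\[
 \|D\|_{\cB,\cL}^{2^{b+r}}\le\E_{h\sim\cB}\big\|\cD_{\cL}(\Delta_hD)\big\|_{\cS}.
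\]
\end{lemma}

\begin{proof}
If $b=0$, the left-hand side equals $\E_xD(x)\cD_{\cL}D(x)$, and the claim is immediate. Let $b\ge1$. Write $D=\E_\alpha\E_{t\in T}g_{\alpha,t}$, where $\alpha$ ranges over a finite probability space and each family $(g_{\alpha,t})_{t\in T}$ is admissible. The map $f\mapsto\|f\|_{\cB}^{2^b}$ is convex, so
\begin{align*}
 \|D\|_{\cB,\cL}^{2^{b+r}}
 &=\E_{h'\sim\cL}\|D\,\Delta^*_{h'}D\|_{\cB}^{2^b}
 \le\E_{h'\sim\cL}\E_{\alpha,t}\|g_{\alpha,t}\,\Delta^*_{h'}D\|_{\cB}^{2^b}\\
 &=\E_{h\sim\cB}\E_x\Big(\E_{\alpha,t}\Delta_hg_{\alpha,t}(x)\Big)\Big(\E_{h'\sim\cL}\Delta^*_{h'}\Delta_hD(x)\Big).
\end{align*}
For each $h$ and $\alpha$, the family $(\Delta_hg_{\alpha,t})_{t\in T}$ is admissible. So the first factor in the last line belongs to $\cS$. The second factor is $\cD_{\cL}(\Delta_hD)$.
\end{proof}

\begin{lemma}\label{lem:step}
For every $a\ge1$ there is an integer $a'>a$, depending only on $a$ and $d$, such that for all $D\in\cS$ and all lists $\cB$ of length $b\ge0$,
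\begin{align}
 \|D\|_{\cB,\lambda_a}^{2^{b+1}}&\le\|D\|_{\cB,\nu_{a'}}^{2^b}+O(w^{-c}),\label{eq:smoothing}\\
 \|D\|_{\cB,\nu_a,\nu_a}^{2^{b+2}}&\le\|D\|_{\cB,\nu_{a'}}^{2^b}+O(w^{-c}).\label{eq:lowering}
\end{align}
\end{lemma}

\begin{proof}
Let $a'>a+1$ be given by Proposition \ref{prop:structured} for level $a+1$. Let $\cL$ be either $(\lambda_a)$ or $(\nu_a,\nu_a)$. We claim that for every $1$-bounded $F$, the function $u=\cD_{\cL}F$ is structured at level $a+1$ and satisfies
\begin{equation}\label{eq:claim}
 \|\nu_{a'}*u\|_1\le\|\nu_{a'}*F\|_2+O(1/Q).
\end{equation}
Granting this, \eqref{eq:structured2} gives $\|\cD_{\cL}F\|_{\cS}\le\|\nu_{a'}*F\|_2+O(w^{-c})$. By Lemma \ref{lem:convexity}, the left-hand sides of \eqref{eq:smoothing} and \eqref{eq:lowering} are then at most
\[
 \E_{h\sim\cB}\|\nu_{a'}*\Delta_hD\|_2+O(w^{-c}).
\]
The lemma follows from Cauchy--Schwarz and \eqref{eq:recursion}.

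If $\cL=(\lambda_a)$, then $u=\lambda_a*(\lambda_a*\overline F)$. This satisfies Definition \ref{def:structured}(1) at level $a+1$ by \eqref{eq:folner}. It satisfies \eqref{eq:claim} because convolutions commute and do not increase norms.

Now let $\cL=(\nu_a,\nu_a)$. Write $\Gamma=\Gamma_B(Q^a)$, and let $\mu$ be the distribution of the difference of two independent uniform elements of $\Gamma$. Fix $x$ and put $F_x(y)=F(x+v_B(y))$. For $l\in\Gamma_B(Q^{a+1})$,
\[
 u(x+v_B(l))=\E_{y,y'\sim\mu}\overline{F_x(l+y)}\;\overline{F_x(l+y')}\,F_x(l+y+y').
\]
By \eqref{eq:folner} we may replace $y'$ by $y'-l$ at a cost of $O(1/Q)$. This gives
\begin{equation}\label{eq:convolution}
 u(x+v_B(l))=\sum_y\mu(y)\psi(y)\overline{F_x(l+y)}+O(1/Q),
\end{equation}
where $\psi(y)=\E_{y'\sim\mu}\overline{F_x(y')}F_x(y+y')$ is $1$-bounded and does not depend on $l$. Averaging \eqref{eq:convolution} over $l\in\Gamma_B(Q^{a'})$ yields
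\[
 |\nu_{a'}*u(x)|\le\E_{y\sim\mu}\big|\nu_{a'}*F(x+v_B(y))\big|+O(1/Q),
\]
and averaging over $x$ proves \eqref{eq:claim}.

To see that $u$ is structured, define functions on $\Z^B$ by $\varphi=\mu\psi$ and $\chi=1_{\Gamma+\Gamma+\Gamma}\overline{F_x}$. Then $\|\varphi\|_{\ell^2}^2\le\max\mu\le1/|\Gamma|$ and $\|\chi\|_{\ell^2}^2\le3^d|\Gamma|$. With the convention $\wh\chi(\xi)=\sum_y\chi(y)e(-\xi\cdot y)$, the sum in \eqref{eq:convolution} equals
\[
 \sum_y\varphi(y)\chi(l+y)=\int_{\T^B}\wh\varphi(-\xi)\wh\chi(\xi)e(\xi\cdot l)\,d\xi.
\]
By Cauchy--Schwarz and Parseval, the function $\wh\varphi(-\xi)\wh\chi(\xi)$ has $L^1$ norm at most $3^{d/2}$. So $u$ satisfies Definition \ref{def:structured}(2) at level $a+1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dual}}

Let $D\in\cS$. By \eqref{eq:S-norm} and Proposition \ref{prop:pet},
\[
 \|D\|_2^2\le\|\overline D\|_{\cS}\ll\|D\|_{\lambda_{d+1}^{\times s}}^c+w^{-c}.
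\]
Applying \eqref{eq:smoothing} to each of the $s$ entries in turn, we find $a\ll1$ such that
\begin{equation}\label{eq:iterate}
 \|D\|_2\ll\|D\|_{\nu_a^{\times s}}^c+w^{-c}.
\end{equation}
If $s\ge2$, use \eqref{eq:lowering} to replace two copies of $\nu_a$ by one copy of $\nu_{a'}$. Then use Lemma \ref{lem:monotone} and \eqref{eq:folner} to replace the remaining copies of $\nu_a$ by $\nu_{a'}$. This gives \eqref{eq:iterate} with $(a',s-1)$ in place of $(a,s)$ and a smaller $c$. After $O(1)$ repetitions we reach $s=1$, which is the assertion of the proposition. \qed

\subsection{Proof of Theorem \ref{thm:twisted}}

Let $a$ be as in Proposition \ref{prop:dual}, and let $D\in\cS$. The function $D'=\frac12(D-\nu_{a+1}*D)$ lies in $\cS$, and $\nu_a*D'=O(1/Q)$ pointwise by \eqref{eq:folner}. Proposition \ref{prop:dual} applied to $D'$ gives
\[
 \|D-\nu_{a+1}*D\|_2\ll w^{-c}.
\]
Put $u=\nu_{a+1}*f_m$. Since $\nu_{a+1}$ is symmetric, $\E_x(f_m-u)D=\E_xf_m(D-\nu_{a+1}*D)$. Hence $\|f_m-u\|_{\cS}\ll w^{-c}$.

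This holds for every frame satisfying \eqref{eq:M-large}, and $u$ does not depend on $\gamma$. Applying it with $\gamma+y$ in place of $\gamma$, we conclude from \eqref{eq:S-norm} that
\[
 \|\cA^y(f_m)-\cA^y(u)\|_1\ll w^{-c}\qquad\text{for all }y\in\Z^d.
\]
By \eqref{eq:folner}, $u$ satisfies Definition \ref{def:structured}(1) at level $a+2$. So Proposition \ref{prop:structured} provides $a'\ll1$ with $\|\cA^y(u)-\cA^0(u)\|_1\ll w^{-c}$ for all $y\in\Gamma(Q^{a'})$. The triangle inequality gives the same bound for $f_m$. Together with Lemma \ref{lem:base}, this completes the induction and proves Theorems \ref{thm:twisted} and \ref{thm:counting}. \qed

\section{The entropy increment and completion of proof}\label{sec:entropy}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:counting}, and we prove Proposition \ref{prop:barrier}.

\subsection{Two lemmas on densities}

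A \emph{density} on $G$ is a nonnegative function of mean one. Its entropy is $\operatorname{Ent}(g)=\E_xg(x)\log g(x)$, with $0\log0=0$. We have $0\le\operatorname{Ent}(g)\le\log\|g\|_\infty$.

\begin{lemma}\label{lem:entropy}
Let $g$ be a density, let $\mu$ be a probability measure on $G$, and let $p\in G$. Then $\operatorname{Ent}(\mu*g)\le\operatorname{Ent}(g)$ and
\[
 \|g-\tau_pg\|_1\le\sqrt{8\big(\operatorname{Ent}(g)-\operatorname{Ent}(\mu*g)\big)}+\|\mu-\tau_p\mu\|_{\ell^1}.
\]
\end{lemma}

\begin{proof}
Put $g'=\mu*g$ and $J=\operatorname{Ent}(g)-\operatorname{Ent}(g')$. By Pinsker's inequality,
\[
 J=\E_{z\sim\mu}\E_x\,\tau_zg(x)\log\frac{\tau_zg(x)}{g'(x)}\ge\tfrac12\E_{z\sim\mu}\|\tau_zg-g'\|_1^2.
\]
So $J\ge0$, and some $z$ satisfies $\|\tau_zg-g'\|_1\le\sqrt{2J}$. For this $z$,
\[
 \|g-\tau_pg\|_1=\|\tau_zg-\tau_p\tau_zg\|_1\le2\sqrt{2J}+\|g'-\tau_pg'\|_1.
\]
The last term is at most $\|\mu-\tau_p\mu\|_{\ell^1}\|g\|_1=\|\mu-\tau_p\mu\|_{\ell^1}$.
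\end{proof}

The next lemma is a stable version of the H\"older argument used to bound the main term in \cite{Chu,HS}. The essential feature is that it involves no upper bound on $u$.

\begin{lemma}\label{lem:lower}
Let $u$ be a density, let $\kappa_1,\dots,\kappa_m$ be symmetric probability measures on $G$, and put $g_i=\kappa_i*u$. For all $p_1,\dots,p_m\in G$,
\[
 \E_xu(x)\prod_{i=1}^m(\kappa_i*g_i)(x+p_i)\ge1-\frac{m+1}2\sum_{i=1}^m\|g_i-\tau_{p_i}g_i\|_1.
\]
\end{lemma}

\begin{proof}
Let $X$ be a random element of $G$ with density $u$. Put $X_i=X+Z_i$, where the $Z_i\sim\kappa_i$ are independent of each other and of $X$. The left-hand side is $\E\prod_ig_i(X_i+p_i)$. As $\kappa_i$ is symmetric, $X_i$ has density $g_i$. Hence $g_i(X_i)>0$ almost surely, and $\E\,g_i(X_i)^{-1}\le1$.

Let $g_i^-=\min(g_i,\tau_{p_i}g_i)$ and $Y=\prod_ig_i^-(X_i)/g_i(X_i)$. Each factor of $Y$ lies in $[0,1]$, so
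\[
 1-\E Y\le\sum_{i=1}^m\E\Big(1-\frac{g_i^-(X_i)}{g_i(X_i)}\Big)
 =\sum_{i=1}^m\|g_i-g_i^-\|_1=\frac12\sum_{i=1}^m\|g_i-\tau_{p_i}g_i\|_1.
\]
On the other hand, H\"older's inequality gives
\[
 (\E Y)^{m+1}\le\big(\E Y^{1/(m+1)}\big)^{m+1}
 \le\Big(\E\prod_{i=1}^mg_i^-(X_i)\Big)\prod_{i=1}^m\E\,g_i(X_i)^{-1}
 \le\E\prod_{i=1}^mg_i(X_i+p_i).
\]
The lemma follows, since $(\E Y)^{m+1}\ge1-(m+1)(1-\E Y)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Write $P$ in the form \eqref{eq:normal-form}. The $B_i$ are disjoint nonempty subsets of $[d]$, so $m\le d$. View $A$ as a subset of $G=(\Z/N\Z)^k$, and put $u=1_A/\delta$.

\medskip
\noindent\emph{The scales.}
Let $a$ be as in Theorem \ref{thm:counting}, and let $C_1\ge3$ be large in terms of $d$ and $\eta$. Put
\[
 w=\lceil C_1\delta^{-C_1}\rceil,\qquad R=\lceil C_1\log(2/\delta)\rceil,\qquad
 Q_r=(Q_*w!)^{a^r}\quad(0\le r\le R).
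\]
Define lengths by downward recursion:
\[
 L_R=Q_R,\qquad M_r=L_{r+1}^3,\qquad L_r=M_r^{d+1}\qquad(0\le r<R).
\]
Since $R$ is logarithmic in $2/\delta$, there is $C=C(d,\eta)\ge1$ such that
\begin{equation}\label{eq:size}
 \log M_0\le(3a(d+1))^R\log(Q_*w!)\ll_{P,\eta}\delta^{-C}.
\end{equation}
Let $\mu_{i,r}$ be the distribution of $\sum_{j\in B_i}y_jv_j$, where the $y_j$ are independent and uniform among the multiples of $Q_r$ in $[-L_r,L_r]$. Put
\[
 \kappa_{i,r}=\mu_{i,r}*\mu_{i,r+1}*\dots*\mu_{i,R},\qquad g_{i,r}=\kappa_{i,r}*u.
\]

\medskip
\noindent\emph{The choice of a scale.}
Each $g_{i,r}$ is a density bounded by $1/\delta$, and $g_{i,r}=\mu_{i,r}*g_{i,r+1}$. By Lemma \ref{lem:entropy}, $\operatorname{Ent}(g_{i,r})$ is nondecreasing in $r$, and it lies in $[0,\log(1/\delta)]$. So there is $0\le r<R$ with
\begin{equation}\label{eq:pigeonhole}
 \sum_{i=1}^m\big(\operatorname{Ent}(g_{i,r+1})-\operatorname{Ent}(g_{i,r})\big)\le\frac{m\log(1/\delta)}R\le\frac d{C_1}.
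\end{equation}
Fix this $r$, and write $\kappa_i=\kappa_{i,r+1}$ and $g_i=g_{i,r+1}$.

By joint intersectivity there is a common root $t_*$ of the $P_i$ modulo $Q_r$. Let
\[
 T=\{t\in[M_r]:\ t\equiv t_*\ (\mathrm{mod}\ Q_r)\}.
\]
As $Q_r$ divides $M_r$, we have $|T|=M_r/Q_r\ge w$. For $t\in T$ and $j\in B_i$, the integer $\gamma_j(t)$ is a multiple of $Q_r$, and $|\gamma_j(t)|\le Q_*M_r^d\le L_r/w$. Translation by $P_i(t)$ therefore changes $\mu_{i,r}$ by $O(1/w)$ in $\ell^1$. Lemma \ref{lem:entropy} and \eqref{eq:pigeonhole} now give
\begin{equation}\label{eq:invariance}
 \|g_i-\tau_{P_i(t)}g_i\|_1\ll C_1^{-1/2}\qquad\text{for all }t\in T\text{ and }i\in[m].
\end{equation}

\medskip
\noindent\emph{The count.}
Every element of the support of $\kappa_i*\kappa_i$ has the form $\sum_{j\in B_i}y_jv_j$, where $y_j$ is a multiple of $Q_{r+1}=Q_r^a$ and
\[
 |y_j|\le2(L_{r+1}+\dots+L_R)\le4L_{r+1}\le L_{r+1}^2\le M_r/Q_r^a.
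\]
Apply Theorem \ref{thm:counting} with $Q=Q_r$, $M=M_r$ and $f_0=\dots=f_m=1_A$, and average over independent $h_i\sim\kappa_i*\kappa_i$. After division by $\delta^{m+1}$ this gives
\[
 \Lambda_T(u,\dots,u)=\E_{t\in T}\E_xu(x)\prod_{i=1}^m(\kappa_i*g_i)(x+P_i(t))+O(\delta^{-m-1}w^{-c}).
\]
By Lemma \ref{lem:lower} and \eqref{eq:invariance}, if $C_1$ is large enough then
\[
 \Lambda_T(u,\dots,u)\ge1-O(C_1^{-1/2})-O(\delta^{-m-1}w^{-c})\ge1-\eta/2.
\]

The polynomials $0,P_1,\dots,P_m$ are distinct, so only $O(1)$ integers $t$ are degenerate. They contribute $O(\delta^{-m-1}/w)\le\eta/4$ to $\Lambda_T(u,\dots,u)$. Hence for some nondegenerate $t\in[M_0]$, at least $(1-3\eta/4)\delta^{m+1}N^k$ points $x\in[N]^k$ have the property that \eqref{eq:progression} lies in $A$ modulo $N$.

For all but $O_P(M_0^dN^{k-1})$ of these points, the progression lies in $[N]^k$, and hence in $A$ itself. By \eqref{eq:size}, if $C_0$ is large in terms of $P$ and $\eta$, then $M_0\le\exp(C_0\delta^{-C})$, and the hypothesis $N\ge\exp(C_0\delta^{-C})$ makes the number of exceptional points at most $\eta\delta^{m+1}N^k/4$. This proves Theorem \ref{thm:main}, and with it Corollary \ref{cor:density}. \qed

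\subsection{Proof of Proposition \ref{prop:barrier}}

For $0\le r\le R$, choose a corner-free set $S_r\subset(\Z/2^{2^r}\Z)^m$ of density $\rho_m(2^{2^r})$. Let $A$ be the set of $x\in[N]^m$ whose reduction modulo $2^{2^r}$ lies in $S_r$ for every $r$. If the $S_r$ are translated independently and uniformly at random, the expected density of $A$ is $\prod_r\rho_m(2^{2^r})$. Fix translates for which the density is at least this large.

Suppose that $A$ contains \eqref{eq:progression} with $t\ne0$, and let $2^v$ be the largest power of two dividing $t$. Since $|t|\le|t+2t^2|<N$, we have $v<2^R$. Let $r\ge0$ be minimal with $2^r>v$. Then $r\le R$ and $2^r\le2v+1$. Modulo $2^{2^r}$ we therefore have $t\not\equiv0$ and $P_i(t)\equiv te_i$ for all $i$. The progression reduces to a corner in $S_r$, which is a contradiction. \qed

\end{document}
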